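\documentclass[10pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}

\title{Strong coniveau modulo torsion on unirational varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\def\CC{{\mathbb{C}}}
\def\PP{{\mathbb{P}}}
\def\QQ{{\mathbb{Q}}}
\def\ZZ{{\mathbb{Z}}}
\def\cO{{\mathcal{O}}}
\def\cA{{\mathcal{A}}}
\def\cP{{\mathcal{P}}}
\def\tN{{\widetilde{N}}}
\def\tS{{\widetilde{S}}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\dv}{div}

\begin{document}

\begin{abstract}
Voisin proved that the third integral cohomology group of a rationally connected
threefold has strong coniveau one modulo torsion. We show that this fails in every
higher dimension. For each prime $p$ we construct a smooth projective unirational
variety of dimension $p+2$ whose classes of strong coniveau one and torsion classes
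all lie in a subgroup of index $p$ of $H^3$. As a consequence, the Abel--Jacobi maps
of its families of codimension two cycles with smooth projective base all lift to one
non trivial \'etale cover of the intermediate Jacobian.
\end{abstract}

\maketitle

\section{Introduction}

The coniveau filtration has been central to the study of algebraic cycles since
Grothendieck's formulation of the generalized Hodge conjecture. A cohomology class
on a smooth complex projective variety $X$ has {\it coniveau one} if it vanishes outside
a divisor. It has {\it strong coniveau one} if it is a sum of push-forwards from smooth
projective varieties of smaller dimension. In degree three this defines subgroups
$$\tN^1H^3(X,\ZZ)\subset N^1H^3(X,\ZZ)\subset H^3(X,\ZZ).$$
The two notions agree with rational coefficients. Benoist and Ottem discovered that
they can differ over the integers \cite{bo}.

Rationally connected varieties are a natural testing ground, since they satisfy
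$N^1H^3=H^3$ \cite[Section 3]{ctv}. The following results are known for them.
\begin{enumerate}
\item In dimension three, $\tN^1H^3$ surjects onto $H^3/\mathrm{torsion}$. This is a
theorem of Voisin, who raised the question of what happens in higher dimensions
\cite[Question 3.1]{voisin}.
\item Tian removed the torsion from that statement: $\tN^1H^3=H^3$ in dimension three
\cite{tian}.
\item In each even dimension at least six, Ottem and Rennemo found a Fano manifold
with $H^3=\ZZ/2$ and $\tN^1H^3=0$ \cite{or}.
\end{enumerate}
The latter examples only involve two-torsion classes. They say nothing about the lattice
$H^3/\mathrm{torsion}$, which is the subject of Voisin's theorem and governs the
intermediate Jacobian $J(X)$. We show that the theorem fails for this lattice as soon as
the dimension is four, and that every prime can be responsible for a failure.

\medskip\noindent {\bf Theorem}.
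{\it For every prime $p$ there exist a smooth projective unirational variety $X$ of
dimension $p+2$ and a surjective homomorphism $H^3(X,\ZZ)\to\ZZ/p$ which vanishes on
$\tN^1H^3(X,\ZZ)$ and on the torsion subgroup. The same holds for $X\times\PP^k$,
for all $k$.}

\medskip
Taking $p=2$, we see that Voisin's statement holds for all rationally connected
$n$-folds if and only if $n\le 3$. For any $p$, the dimension $p+2$ is the smallest one in
which the obstruction we use can be non zero. In terms of cycles we get:

\medskip\noindent {\bf Corollary}.
{\it For $X$ as above there is an isogeny $J'\to J(X)$ of degree $p$ with the following
property. For every connected smooth projective variety $T$ and every cycle in
$CH^2(T\times X)$, the Abel--Jacobi map $T\to J(X)$ lifts to $J'$. In particular it is
never surjective with connected fibers.}

\medskip
This is stronger than the absence of a universal codimension two cycle, which already
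occurs for unirational threefolds \cite{voisin2}.

Our variety $X$ is a Severi--Brauer fibration over a rational threefold, with disconnected
discriminant. Producing a Brauer class in this way is the idea of Artin and Mumford
\cite{am}, developed by Colliot-Th\'el\`ene and Ojanguren \cite{cto}. Testing strong
coniveau with Steenrod operations is the idea of \cite{bo}. We add two ingredients.
One is a formula that computes a Steenrod operation on $X$ from the discriminant
(Proposition \ref{formula}). The other is a family of surfaces on which this formula
gives a non zero answer (Proposition \ref{epsilon}). For $p=2$ they are Enriques surfaces
whose Brauer class dies on the K3 cover, a phenomenon studied by Beauville
\cite{beauville}.

\section{Two tools}

We work over $\CC$. We fix a prime $p$ and a primitive $p$-th root of unity $\zeta$, which
identifies $\mu_p$ with $\ZZ/p$. An integral class and its reduction modulo $p$ are denoted
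by the same letter, and $\beta$ is the integral Bockstein. We write $\cP$ for the first
Steenrod power, with $\cP=Sq^2$ if $p=2$. It raises degrees by $2p-2$.

\subsection{The obstruction}
If $X$ is smooth and projective of dimension $n$, the group $\tN^1H^3(X,\ZZ)$ is generated
by the classes $f_*y$, where $f:W\to X$ is a morphism from a smooth projective variety
of dimension $n-1$, and $y\in H^1(W,\ZZ)$. We use the obstruction of \cite{bo} in the
following form.

\begin{lemma}\label{obstruction}
If $x\in\tN^1H^3(X,\ZZ)$, then $\cP x$ is the reduction of an integral class.
\end{lemma}

\proof The Riemann--Roch formula for Steenrod operations \cite{ah} gives
$$\cP f_*y=f_*(\cP y+\nu y),$$
where $\nu$ is the sum of the $(p-1)$-th powers of the Chern roots of $f^*T_X-T_W$.
The class $\nu$ is integral, and $\cP y=0$ because $y$ has degree one. \qed

\subsection{Cyclic algebras}
A Brauer class $\gamma$ on a smooth variety $U$ defines, through the exponential
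sequence, a torsion class $[\gamma]\in H^3(U,\ZZ)$. An Azumaya algebra of degree $p$ has
a class $w\in H^2(U,\ZZ/p)$, and its Brauer class $\gamma$ satisfies $[\gamma]=\beta w$.
For the endomorphism algebra of a vector bundle, $w=\pm c_1$. We will need the following
standard facts, for which we refer to \cite{cts}.
\begin{enumerate}
\item (Purity.) $\Br(U)$ is the subgroup of $\Br(\CC(U))$ of classes whose residue
$\partial_W\in H^1(\CC(W),\QQ/\ZZ)$ vanishes for every prime divisor $W\subset U$.
\item If $U$ is projective and unirational, $\Br(U)$ is the torsion subgroup of
$H^3(U,\ZZ)$. It is zero if $U$ is rational.
\item The Brauer group of a field surjects onto that of any Severi--Brauer variety over
this field.
\item For a class coming from $H^2(U,\ZZ/p)$, the residue along a smooth boundary divisor
is, up to a universal sign, the topological residue, obtained by integration over the
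small circles around this divisor.
\end{enumerate}

Let $\rho:\widetilde U\to U$ be an \'etale cyclic cover of degree $p$, with group generated by
$\sigma$, obtained generically by extracting a $p$-th root of a function $g$. Let
$\chi\in H^1(U,\ZZ/p)$ be its class. For $h\in\CC(U)^*$, the cyclic algebra $(g,h)$ is
generated by $\CC(\widetilde U)$ and an element $y$, with $y^p=h$ and $yf=\sigma^*(f)y$.
Its Brauer class is multiplicative in $h$, and trivial when $h$ is a norm. We normalize
residues so that
$$\partial_W(g,h)=\mathrm{ord}_W(h)\,\chi_{|W}.$$

\begin{lemma}\label{azumaya}
Suppose that $\dv h=\rho_*\Theta$ for some divisor $\Theta$ on $\widetilde U$. Let
$\Theta_j=\sum_{0\le i<j}(\sigma^i)^*\Theta$. Then
$$\cA=\bigoplus_{j=0}^{p-1}\rho_*\cO(\Theta_j)\,y^j$$
is an Azumaya algebra of degree $p$ on $U$, with generic fiber $(g,h)$. Its class $w$
satisfies $\rho^*w=\pm\sum_j\Theta_j$.
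\end{lemma}

\proof Locally on $U$ we can write $\Theta=\dv\theta$. Then $\cA$ is generated by
$\rho_*\cO$ and $\theta^{-1}y$, whose $p$-th power $h/\Nm\theta$ is a unit. So $\cA$ is
Azumaya. It is a locally free left $\rho_*\cO$-module of rank $p$, and right
multiplication identifies $\rho^*\cA^{op}$ with the endomorphism algebra of
$\bigoplus_j\cO(\Theta_j)$. \qed

\section{Some surfaces}

\subsection{Equations}
Let $Y_0=(\PP^1)^3$, with affine coordinates $t_1,t_2,t_3$, and let
$$\sigma(t_1,t_2,t_3)=(\zeta t_1,\zeta t_2,\zeta t_3).$$
This automorphism has eight fixed points. Its field of invariants is generated by
$t_1/t_2$, $t_3/t_2$ and $g=t_2^p$, so the quotient is rational. We regard sections of
$\cO(a,b,c)$ as polynomials. The letters $\rho$ and $\chi$ will refer to the quotient by
$\sigma$, and to all the covers deduced from it by base change.

Choose general constants $u_0,u_1$. For $k=0,1$, let
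$$q_k=t_1-u_kt_2,\qquad \Phi_k=t_1t_2(t_3-\zeta^k)+t_2+t_3-1.$$
These are sections of $\cO(1,1,0)$ and $\cO(1,1,1)$. The two invariant surfaces
$Q_k=\{q_k=0\}\simeq\PP^1\times\PP^1$ meet transversely along the lines
$$\ell=\{t_1=t_2=0\}\qquad\mathrm{and}\qquad \ell'=\{t_1=t_2=\infty\}.$$
On $Q_k$ the equation $\Phi_k=0$ defines a smooth rational curve $C_k$, the graph
$$t_3=\frac{\zeta^ku_kt_2^2-t_2+1}{u_kt_2^2+1}.$$
The important point is that $C_k$ meets $\ell$ at $t_3=1$, and $\ell'$ at $t_3=\zeta^k$.
In particular the $p$ curves $\sigma^jC_k$ are distinct.

The norms $\Nm\Phi_k=\prod_j(\sigma^j)^*\Phi_k$ are invariant sections of $\cO(p,p,p)$.
Their restrictions to $\ell$ and to $\ell'$ are equal to $\prod_j(\zeta^jt_3-1)$,
independently of $k$. Since $H^1(Y_0,\cO(p-2,p-2,p))=0$, there is a section $F$ of
$\cO(p,p,p)$ such that
\begin{equation}\label{restriction}
F_{|Q_0}=\Nm\Phi_0\qquad\mathrm{and}\qquad F_{|Q_1}=\Nm\Phi_1 .
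\end{equation}
By averaging we can take it invariant.

\begin{lemma}\label{smooth}
For a general invariant $F$ satisfying \eqref{restriction}, the surface $\tS=\{F=0\}$ is
smooth and contains no fixed point of $\sigma$.
\end{lemma}

\proof We may add to $F$ the product of $q_0q_1$ by any combination of the sections
$t_1^{p-2}$, $t_2^{p-2}$, $t_1^{p-2}t_3^p$, $t_2^{p-2}t_3^p$ of $\cO(p-2,p-2,p)$. These have
no common zero outside $\ell\cup\ell'$. So the base locus of our system is the curve
$$\Lambda=\bigcup_{j,k}\sigma^jC_k,$$
which contains no fixed point, and $\tS$ is smooth outside $\Lambda$ by Bertini's theorem.
It is also smooth at the smooth points of the reduced curves $\tS\cap Q_k$. The singular
points of these curves are finite in number and lie outside $\ell\cup\ell'$. At each of
them the derivative of $F$ normal to $Q_k$ can be changed at will, so it is non zero for
a general $F$. \qed

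\subsection{A Brauer class}
Let $S=\tS/\sigma$. The function $\varphi=q_0/q_1$ is invariant, and its divisor on $S$ is
$\rho_*(C_0-C_1)$. By Lemma \ref{azumaya}, the class $b=(g,\varphi)$ belongs to $\Br(S)$.

\begin{prop}\label{epsilon}
The number $\epsilon=\int_S\chi\cup[b]\in\ZZ/p$ is equal to $\pm1$, where the sign depends
only on our conventions.
\end{prop}

\proof The surface $\tS$ meets $\ell$ and $\ell'$ transversely, at the points where
$t_3=\zeta^j$. We blow up these $2p$ points, and their two images in $S$. This does not
change $\epsilon$, and we keep the same notation for the blown up surfaces and for the strict
transforms of $C_0,C_1$. Let $A_j$ and $A'_j$ be the exceptional curves over
$(0,0,\zeta^j)$ and $(\infty,\infty,\zeta^j)$. They map isomorphically onto two curves
$A,A'\subset S$.

Now $u=t_1/t_2$ is a morphism to $\PP^1$, and $\varphi=(u-u_0)/(u-u_1)$ still has divisor
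$\rho_*\Theta$, for $\Theta=C_0-C_1$. Let $w$ be the class of the algebra $\cA$ given by
Lemma \ref{azumaya}. Since the Bockstein vanishes into the top degree,
$$\epsilon=\int_S\chi\cup\beta w=\pm\int_S\beta\chi\cup w .$$
Up to sign, $\beta\chi$ is the class of the divisor $\frac1p\dv g$, whose pull-back to
$\tS$ is $\dv t_2$. We have
$$\tfrac1p\dv g=A-A'+G,$$
where $G$ is supported on the fibers $u=0$ and $u=\infty$. Let us evaluate $w$ on each term.

On a component of $G$ the function $\varphi$ is a non zero constant, and the preimage of
this component does not meet $\Theta$. So $\cA$ restricts to the endomorphism algebra of
$\rho_*\cO$, a bundle of degree zero. Hence $w\cdot G=0$.

The only exceptional curves met by $C_0$ are $A_0$ and $A'_0$, while $C_1$ meets $A_0$ and
$A'_1$. All these intersections are simple. So $\Theta\cdot A_i=0$ for all $i$, and
$w\cdot A=0$ by Lemma \ref{azumaya}. On the other hand $\Theta\cdot A'_0=1$,
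$\Theta\cdot A'_1=-1$, and $\Theta\cdot A'_i=0$ otherwise. For $0\le j\le p-1$, the number
$$\Theta_j\cdot A'_0=\sum_{0\le i<j}\Theta\cdot A'_i$$
is therefore one if $j=1$, and zero if not. Thus $w\cdot A'=\pm1$. \qed

\section{The Severi--Brauer fibration}

\subsection{Two disjoint surfaces}
Let $\tS_1=\{F_1=0\}$ be a surface as in Lemma \ref{smooth}. The torus $(\CC^*)^3$ acts on
$Y_0$ and commutes with $\sigma$. The surface $\tS_1$ contains no orbit, since it contains no
fixed point, and each component of $\Lambda$ meets the open orbit. By Kleiman's theorem, a
general translate $\theta\Lambda$ meets $\tS_1$ transversely, at smooth points of
$\theta\Lambda$.

Let $\tS_2=\{F_2=0\}$ be the translate by $\theta$ of a general surface as in Lemma
\ref{smooth}. It is transverse to $\tS_1$ along $\theta\Lambda$ by the choice of $\theta$, and
elsewhere by Bertini's theorem. So $\Gamma=\tS_1\cap\tS_2$ is a smooth curve. It is
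connected because both surfaces are ample.

Let $Y$ be the blow-up of $Y_0$ along $\Gamma$. The quotient $Y/\sigma$ has eight singular
points. It contains two disjoint smooth surfaces $S_i=\tS_i/\sigma$, which avoid those
points. On $S_i$ we have a function $\varphi_i$, with divisor of the form
$\rho_*\Theta^{(i)}$, and the class $b_i=(g,\varphi_i)\in\Br(S_i)$ satisfies
$$\int_{S_i}\chi\cup[b_i]=\epsilon\qquad (i=1,2).$$

\subsection{Extending the Brauer classes}
Let $L$ be a sufficiently high power of an ample line bundle on $Y$. The product of its
translates by $\sigma$ descends to an ample line bundle $\Nm L$ on $Y/\sigma$. Let $s$ be a
general section of $L$. On $\tS_i$, choose a general member
$$\Xi_i=\Theta^{(i)}+\dv s_{|\tS_i}+\dv\psi_i$$
of the very ample system $|L_{|\tS_i}(\Theta^{(i)})|$. This curve is irreducible and not
$\sigma$-invariant, so it maps birationally onto its image in $S_i$. The latter is the zero
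divisor of the section $\varphi_i\Nm(\psi_is)$ of $\Nm L_{|S_i}$.

By Serre vanishing these two sections extend to a section $f$ of $\Nm L$. We may suppose
that $\Nm L(-S_1-S_2)$ is very ample. Then, for a general extension, $S_0=\{f=0\}$ is a
prime divisor avoiding the singular points of $Y/\sigma$. We set
$$h=f/\Nm s,\qquad\mathrm{so\ that}\qquad h_{|S_i}=\varphi_i\Nm\psi_i .$$

Now resolve the eight singular points, and call $R$ the exceptional locus. Then blow up
over the curves $S_0\cap S_i=\rho(\Xi_i)$, until the strict transforms $D_0,D_1,D_2$ of
$S_0,S_1,S_2$ are pairwise disjoint, with $D_1$ and $D_2$ smooth. We get a smooth projective
rational threefold $B$, and the cover $\rho$ is \'etale over $B-R$. Let
$D=D_0\cup D_1\cup D_2$, and consider the Brauer classes
$$\alpha_0=(g,h),\qquad \alpha'=(g,F_1/F_2),\qquad \delta=\alpha_0+\alpha'=(g,hF_1/F_2).$$

\begin{prop}\label{classes}
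These classes have the following properties.
\begin{enumerate}
\item $\alpha_0\in\Br(B-D_0)$ and $\alpha'\in\Br(B-D_1-D_2)$. The residues of $\delta$ along
$D_0,D_1,D_2$ are $\chi,\chi,-\chi$.
\item $\delta$ is represented on $B-R-D$ by an Azumaya algebra of degree $p$.
\item $\int_{D_i}\chi\cup[\alpha_0]=\epsilon$ for $i=1,2$.
\end{enumerate}
\end{prop}

\proof An exceptional divisor over $\rho(\Xi_i)$ maps either to a point, or onto this curve.
In both cases the cover is trivial over its generic point, so this divisor belongs to
the image of $\rho_*$. So does the divisor of $\Nm s$. Hence on $B-R$,
$$\dv h\equiv D_0\qquad\mathrm{and}\qquad\dv(F_1/F_2)\equiv D_1-D_2$$
modulo the image of $\rho_*$. Lemma \ref{azumaya} gives (2), and (1) away from $R$. The
functions $h$ and $F_1/F_2$ are invertible at the singular points of $Y/\sigma$. They are
therefore $p$-th powers in the completed local rings, and the residues along $R$ vanish.

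Finally $D_i$ maps birationally to $S_i$, and the restriction of $\alpha_0$ to $D_i$ agrees
with the pull-back of $b_i$ at the generic point. So these two classes are equal, which
proves (3). \qed

\subsection{The variety and its Brauer group}
Let $X$ be a smooth projective variety with a morphism $\pi:X\to B$, whose restriction over
$B-R-D$ is the Severi--Brauer scheme of the algebra of Proposition \ref{classes}. Its
dimension is $p+2$. Since $\delta$ splits over $\CC(Y_0)$, the variety $X$ is dominated by
$Y_0\times\PP^{p-1}$, hence unirational.

In $\Br(\CC(X))$ we have $\pi^*\delta=0$, and we let
$$\alpha=\pi^*\alpha_0=-\pi^*\alpha'.$$
This class is unramified over $B-D_0$ and over $B-D_1-D_2$. These two open sets cover
$B$, so $\alpha\in\Br(X)$.

\begin{prop}\label{brauer}
The torsion subgroup of $H^3(X,\ZZ)$ is generated by $[\alpha]$.
\end{prop}

\proof Any $\tau\in\Br(X)$ is the pull-back of some $\tau_0\in\Br(\CC(B))$. Let $W$ be a
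prime divisor of $B$. Consider a discrete valuation ring dominating $\cO_{B,W}$ with
ramification index one, whose fraction field $K$ splits $\delta$. The generic fiber of $\pi$
has a $K$-point, and this point extends to the valuation ring because $X$ is proper. So
$\tau_0$ is unramified over $K$. In other words $\partial_W\tau_0$ dies in the residue field
of $K$.

If $W\not\subset D$, we take the local ring, at the generic point of its special fiber, of a
Severi--Brauer scheme for $\delta$ over $\cO_{B,W}$. Then $\CC(W)$ is algebraically closed in
the residue field, so $\partial_W\tau_0=0$. If $W=D_i$ we take $K=\CC(Y_0)$, and we find that
$\partial_W\tau_0$ is a multiple of $\chi$. After subtracting multiples of $\alpha_0$ and
$\alpha'$, we may thus suppose that $\tau_0$ is ramified at most along $D_1$, with residue
$m\chi$. It remains to see that $m=0$ in $\ZZ/p$, since then $\tau_0\in\Br(B)=0$.

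Let $E\subset B$ be the divisor coming from the blow-up of $\Gamma$. Since $\Gamma$ is
connected, $\chi_{|E}\ne0$. Let $\alpha_1=(g,F_1/\Nm s')$, for a general section $s'$ of
$\cO(1,1,1)$. As in the proof of Proposition \ref{classes}, this class is ramified only
along $D_1$ and $E$, with residue $\chi$ on both. So $\tau_0-m\alpha_1$ is ramified at most
along $E$. It is therefore unramified in codimension one on the resolution of $Y_0/\sigma$
with exceptional locus $R$. This is a smooth projective rational threefold, so
$\tau_0=m\alpha_1$. Taking residues along $E$ yields $m=0$. \qed

\section{A Steenrod computation}

\subsection{Projective bundles}
Let $\pi:P\to M$ be a $\PP^{p-1}$-bundle with structure group $PGL_p$, over a connected
CW complex, and let $w\in H^2(M,\ZZ/p)$ be its class. Let $K$ be the mapping cylinder of
$\pi$. The pair $(K,P)$ is a bundle over $M$, whose fiber has cohomology $\ZZ$ in degrees
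$3,5,\ldots,2p-1$ and zero otherwise. By the Serre spectral sequence, $H^3(K,P;\ZZ)$ is freely
generated by a canonical class $\omega$. The same spectral sequence provides an
$H^*(M)$-linear integration along the fibers
$$\pi_!:H^k(K,P)\longrightarrow H^{k-2p+1}(M).$$

\begin{lemma}\label{thom}
There exist $c',c''\in(\ZZ/p)^*$, depending only on $p$, such that the image of $\omega$ in
$H^3(K,\ZZ)=H^3(M,\ZZ)$ is $c'\beta w$, and $\pi_!\cP\omega=c''w$.
\end{lemma}

\proof It is enough to treat the case $M=BPGL_p$. Then $H^2(M,\ZZ/p)$ and $H^3(M,\ZZ)$ are
cyclic of order $p$, generated by $w$ and $\beta w$. Moreover $P\simeq BGL_{p-1}$ has no odd
cohomology, so $\omega$ maps to a generator. This gives $c'$.

Certainly $\pi_!\cP\omega=c''w$ for some $c''$, which we compute by pulling back to $BGL_p$.
There $w=\pm c_1$, and $\omega=\pm\partial\xi$ is the coboundary of the relative hyperplane
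class. So $\cP\omega=\pm\partial(\xi^p)$, and $\pi_!\cP\omega=\pm\pi_*\xi^p=\pm c_1$. \qed

\subsection{Localization on the discriminant}
Let $D'$ be either $D_1$ or $D_1\cup D_2$, and let $D''=D-D'$. We say that
$x\in H^3(X,\ZZ)$ is {\it attached to} $D'$ if there exist
$$a'\in H^3(B-D',\ZZ)\qquad\mathrm{and}\qquad a''\in H^3(B-D'',\ZZ)$$
such that $a'-a''=[\delta]$ on $B-D$, and $x$ restricts to $\pi^*a'$ and $\pi^*a''$ over
these two open sets.

\begin{prop}\label{formula}
There exists $c\in(\ZZ/p)^*$, depending only on $p$, such that for any class $x$ attached
to $D'$,
$$\int_X[\alpha]\cup\cP x=c\sum_{D_i\subset D'}\int_{D_i}\partial_{D_i}\delta\cup[\alpha_0].$$
\end{prop}

\proof Let $T$ be a closed tubular neighborhood of $D'$, disjoint from $R\cup D''$. Its
boundary $M$ is a union of circle bundles $M_i\to D_i$. Let $V$ be the closure of $B-T$, and
let $X_V,X_T,P$ be the preimages of $V,T,M$ in $X$. Near $M$ the map $\pi$ is a
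$\PP^{p-1}$-bundle, whose class $w$ satisfies $\beta w=[\delta]$. Write $a_0=[\alpha_0]$. This
class is defined on $T$, and $[\alpha]=\pi^*a_0$ on $X_T$. All the signs below are
independent of $i$.

\smallskip\noindent {\it First step}. Integrating over the circles, we get
\begin{equation}\label{circle}
\int_{M_i}a_0\cup w=\pm\int_{D_i}\partial_{D_i}\delta\cup a_0 .
\end{equation}
This is non zero by Propositions \ref{epsilon} and \ref{classes}. As $a_0$ is a torsion class,
$w_{|M_i}$ cannot lift to an integral class. So $\beta w\ne0$ on each $M_i$.

\smallskip\noindent {\it Second step}. We claim that $\cP a'=0$ in $H^{2p+1}(V,\ZZ/p)$. For
odd $p$ this holds because $V$ has real dimension six. Suppose that $p=2$, and take
coefficients in $\ZZ/2$. By duality, the map $H^5(V,M)\to H^5(V)$ is the map
$H_1(V)\to H_1(V,M)=H_1(B,T)$, which factors through $H_1(B)=0$. So $H^5(V)$ injects into
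$H^5(M)$. On $M$ we have
$$Sq^2a'=Sq^2a''+Sq^2[\delta].$$
The first term is zero since it comes from $H^5(T)=0$. By Wu's formula the second one is
$c_1(B)\cup[\delta]$. This is the reduction of a torsion class of the free group
$H^5(M,\ZZ)$, so it is zero as well.

\smallskip\noindent {\it Third step}. We replace $X$ by a simpler space. Take two copies
$K_1,K_2$ of the mapping cylinder of $P\to M$, and let
$$Z_1=V\cup_MK_1,\qquad Z_2=K_2\cup_MT,\qquad Z=Z_1\cup_PZ_2 .$$
Thus $Z_1\simeq V$ and $Z_2\simeq T$. A two-sided collar of $P$ in $X$ gives a map
$q:X\to Z$ which is the identity on $P$, and whose restrictions $X_V\to Z_1$ and
$X_T\to Z_2$ are homotopic to $\pi$.

The classes $a'$ and $a''$ agree on $P$, so they are the restrictions to $Z_1$ and $Z_2$ of
some $z\in H^3(Z,\ZZ)$. The difference $x-q^*z$ vanishes on $X_V$ and $X_T$, so it is the
Mayer--Vietoris coboundary of a class of $H^2(P,\ZZ)$. Adding to $z$ the coboundary of the same
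class, we may suppose that $x=q^*z$.

By the second step, $\cP z$ lifts to a class $y\in H^{2p+1}(Z,Z_1)=H^{2p+1}(Z_2,P)$. Hence
$$\int_X[\alpha]\cup\cP x=\langle\pi^*a_0\cup q^*y,[X_T,P]\rangle
=\langle a_0\cup y,q_*[X_T,P]\rangle .$$
Since $H_{2p+4}(Z_2)=0$, a class of $H_{2p+4}(Z_2,P)$ is determined by its boundary. So
$q_*[X_T,P]$ is the fundamental class $[K_2,P]$. Let $\Sigma=K_1\cup_PK_2\subset Z$, with its
projection $r:\Sigma\to M$. The restriction of $y$ to $(\Sigma,K_1)$ lifts $\cP z_{|\Sigma}$,
and we obtain
\begin{equation}\label{sigma}
\int_X[\alpha]\cup\cP x=\langle r^*a_0\cup\cP z,[\Sigma]\rangle .
\end{equation}

\smallskip\noindent {\it Fourth step}. On $\Sigma$ the class $z-r^*a'$ vanishes along $K_1$. So
over $M_i$ it is the image of a multiple $k_i\omega$ of the generator of
$H^3(\Sigma,K_1;\ZZ)=H^3(K_2,P;\ZZ)$. Restricting to $K_2$ and applying Lemma \ref{thom}, we get
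$$k_ic'\beta w=a''-a'=-\beta w\qquad\mathrm{on}\ M_i .$$
By the first step, $k_i=-1/c'$ modulo $p$. The term $r^*a'$ does not contribute to
\eqref{sigma}, since $M$ has dimension five. The right hand side of \eqref{sigma} is therefore
$$\pm\sum_ik_i\int_{M_i}a_0\cup\pi_!\cP\omega=\mp\frac{c''}{c'}\sum_i\int_{M_i}a_0\cup w,$$
and we conclude by \eqref{circle}. \qed

\section{Consequences}

\subsection{Proof of the Theorem}
Consider the homomorphism
$$\lambda:H^3(X,\ZZ)\longrightarrow\ZZ/p,\qquad \lambda(x)=\int_X[\alpha]\cup\cP x .$$
Since $[\alpha]$ is torsion, $\lambda(x)=0$ whenever $\cP x$ is the reduction of an integral
class. By Lemma \ref{obstruction}, $\lambda$ vanishes on $\tN^1H^3(X,\ZZ)$.

The class $-[\alpha]$ is attached to $D_1\cup D_2$, with $a'=[\alpha']$ and $a''=-[\alpha_0]$.
Propositions \ref{classes} and \ref{formula} give $\lambda(-[\alpha])=c(\epsilon-\epsilon)=0$.
By Proposition \ref{brauer}, $\lambda$ vanishes on the whole torsion subgroup.

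Finally, consider the Mayer--Vietoris sequence
$$H^3(B-D_1,\ZZ)\oplus H^3(B-D_0-D_2,\ZZ)\longrightarrow H^3(B-D,\ZZ)\longrightarrow H^4(B,\ZZ).$$
By Poincar\'e duality the torsion of $H^4(B,\ZZ)$ is isomorphic to that of $H^3(B,\ZZ)$, which is
zero because $B$ is rational. So the torsion class $[\delta]$ can be written as $a'-a''$. Since
$\pi^*[\delta]=0$, the classes $\pi^*a'$ and $\pi^*a''$ glue to a class $x\in H^3(X,\ZZ)$ attached
to $D_1$. Then
$$\lambda(x)=c\,\epsilon\ne0,$$
and $\lambda$ is surjective.

For $X\times\PP^k$ we compose $\lambda$ with the restriction to $X$, which is an isomorphism on
$H^3$ and preserves the conclusion of Lemma \ref{obstruction}. \qed

\medskip\noindent {\it Remark}. One can instead take for $\tS_2$ a general invariant surface of
tridegree $(p,p,p)$, with $\varphi_2=1$. Then $D_2$ contributes zero to \eqref{circle}, whatever
the value of $k_2$, and the same computation gives $\lambda([\alpha])\ne0$. In this variant the
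$p$-torsion class $[\alpha]$ itself fails to have strong coniveau one.

\subsection{Proof of the Corollary}
The lattice $H_1(J(X),\ZZ)$ is $H^3(X,\ZZ)/\mathrm{torsion}$, so the kernel of $\lambda$ defines an
isogeny $J'\to J(X)$ of degree $p$. The Abel--Jacobi map of a cycle $\mathcal Z\in CH^2(T\times X)$
induces on $H_1(T,\ZZ)$ the correspondence $\mathcal Z_*$. We need to check that
$\lambda\circ\mathcal Z_*=0$.

By the Lefschetz theorem we may suppose that $T$ is a curve, and by linearity that $\mathcal Z$ is
irreducible. A resolution $W$ of $\mathcal Z$ has dimension $\dim X-1$. The map $\mathcal Z_*$ is the
composition of the pull-back from $H_1(T,\ZZ)\simeq H^1(T,\ZZ)$ to $H^1(W,\ZZ)$ with the push-forward to
$X$. Its image is thus contained in $\tN^1H^3(X,\ZZ)$, where $\lambda$ vanishes. The last assertion
follows because a proper surjective map with connected fibers is surjective on fundamental
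groups. \qed

\medskip\noindent {\it Question}. If $\dim X\le p+1$, the group $H^{2p+2}(X,\ZZ)$ has no torsion, so
the conclusion of Lemma \ref{obstruction} holds for every class of degree three. Can
$H^3/\tN^1H^3$ nevertheless have $p$-torsion, for a rationally connected variety of such a
dimension? For $p=2$ the answer is no, by \cite{voisin,tian}. We do not know it for odd $p$.

\end{document}
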